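\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tO}{\widetilde{\Omega}}
\newcommand{\hL}{\widehat{\mathbb{L}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ppt}{ppt}
\DeclareMathOperator{\divi}{div}

\numberwithin{equation}{section}
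\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{que}[prop]{Question}

\title{On Global $+$-regularity of Fano Schemes over the Witt Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether a smooth Fano scheme over the Witt vectors of a perfect field of characteristic $p$ is globally $+$-regular. We prove that this holds in relative dimension at most $p-2$, with no assumption on the Frobenius map of the special fiber. For every $p$ we give a counterexample of relative dimension at most $p+3\sqrt p$, so the bound is asymptotically optimal. The same method shows that the plus-pure threshold of an integer polynomial equals its log canonical threshold at all but finitely many primes. The proofs use tame covers, Artin vanishing and integral $p$-adic Hodge theory.
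\end{abstract}

\maketitle

\section{Introduction}

A normal scheme $X$ of mixed characteristic is \emph{globally $+$-regular} if $\cO_X\to f_*\cO_Y$ splits for every finite cover $f:Y\to X$. This notion was introduced in \cite{BMP23} (see also \cite{TY23}), building on the work of Bhatt on absolute integral closures \cite{Bha20} and on the local theory of Ma and Schwede \cite{MS21}. It is the substitute for global $F$-regularity in the absence of a Frobenius map, and it supplies the vanishing and lifting theorems on which the minimal model program for arithmetic threefolds is built.

The expected source of examples is the class of Fano varieties. By a theorem of Schwede and Smith \cite{SS10}, the reductions of a fixed complex log Fano pair are globally $F$-regular for $p\gg0$. Inversion of adjunction \cite{BMP23} then gives global $+$-regularity of its $p$-adic models. However, this argument gives no control over the excluded primes, and it says nothing about a Fano scheme whose special fiber is not $F$-split. Such a scheme is never globally $+$-regular once the base is sufficiently ramified, so the basic question concerns an unramified base:

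\begin{que}\label{mainque}
Let $k$ be a perfect field of characteristic $p>0$, and let $X$ be a smooth projective scheme over $W=W(k)$ with $-K_X$ ample. Is $X$ globally $+$-regular?
\end{que}

The closest earlier work is due to Yoshikawa. He developed Fedder-type criteria in mixed characteristic \cite{Yos25}, and obtained a positive answer for smooth Fano hypersurfaces of degree prime to $p$, under a linear lower bound on $p$ in terms of the dimension \cite{Yos26}. These methods work with the defining equations. Our main result applies to every smooth Fano scheme, and more generally to log Fano pairs that have a log resolution over $W$ (Definition~\ref{def:logres}).

\begin{thm}[Theorem~\ref{thm:logFano}]\label{thm:introFano}
Let $(Z,\Delta)$ be a KLT pair that is projective over $W$ of relative dimension $n\le p-2$, with $-(K_Z+\Delta)$ ample. If $(Z,\Delta)$ has a log resolution over $W$, then it is globally $+$-regular. In particular, Question~\ref{mainque} has a positive answer in relative dimension at most $p-2$.
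\end{thm}

Some bound on the dimension is necessary, and the one above is asymptotically the best possible:

\begin{thm}[Section~\ref{section:examples}]\label{thm:introexample}
For every prime $p$, there is a smooth Fano scheme over $\Z_p$ of relative dimension at most $p+3\sqrt p$ that is not globally $+$-regular.
\end{thm}

Thus the least dimension of a counterexample to Question~\ref{mainque} lies between $p-1$ and $p+3\sqrt p$. We do not determine its exact value. Below we describe the statement behind Theorem~\ref{thm:introFano}, and its local consequences.

\subsection{Traces from alterations.}
The Fano condition enters only at the end of the proof. What we show is that on any smooth projective $W$-scheme of small dimension, every section of an adjoint line bundle is a trace from every alteration.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:introtrace}
Let $X$ be smooth and projective over $W$ of relative dimension $n\le p-2$. Let $A$ be an ample $\Q$-divisor whose fractional part has simple normal crossing support over $W$. Then for every alteration $f:Y\to X$, the trace map
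\[
H^0(Y,K_Y+\lceil f^*A\rceil)\longrightarrow H^0(X,K_X+\lceil A\rceil)
\]
is surjective.
\end{thm}

In the language of \cite{BMP23}, all these sections are $+$-stable. The corresponding statement in characteristic $p$ already fails for curves.

\subsection{Test ideals and thresholds.}
Musta\c t\u a and Srinivas \cite{MuS11} conjectured that the multiplier ideals $\cJ(\fa^t)$ of a complex ideal reduce to the test ideals $\tau(\fa_p^t)$, for all $t$ at once, at a dense set of primes. This includes the conjecture that the $F$-pure threshold equals the log canonical threshold infinitely often \cite{MTW05}. Because of supersingular reductions, one cannot ask for equality at almost all primes. In mixed characteristic this obstruction disappears. Let $\tau_+$ denote the test ideal defined by traces from alterations (Definition~\ref{def:testideal}).

\begin{thm}[Theorem~\ref{thm:testideal}]\label{thm:introtest}
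Let $(Z,\Delta,\fa)$ be a projective triple over $W$ of relative dimension $n\le p-2$ that has a log resolution over $W$. Then $\tau_+(Z,\Delta,\fa^t)=\cJ(Z,\Delta,\fa^t)$ for every rational $t\ge0$.
\end{thm}

The hypotheses hold for the models of any complex triple at almost all primes (Corollary~\ref{cor:spread}). For comparison, the perturbed test ideal of \cite{BMP24} agrees with the multiplier ideal in general, but only after inverting $p$. We obtain the following for the \emph{plus-pure threshold}, which was studied for special families of equations in \cite{CPQ25}, \cite{BJP25} and \cite{Yos25}.

\begin{thm}[Corollary~\ref{cor:ppt}]\label{thm:introppt}
Let $h\in\Z[x_1,\dots,x_n]$ be a nonzero polynomial vanishing at the origin. Then for all but finitely many primes $p$, the plus-pure threshold of $h$ in $\Z_p[x_1,\dots,x_n]_{(p,x_1,\dots,x_n)}$ equals the log canonical threshold $\lct_0(h)$.
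\end{thm}

\subsection{Proof strategies}
By duality, Theorem~\ref{thm:introtrace} amounts to showing that classes in $H^n(X,\cO_X(-\lceil A\rceil))/p^m$ survive on every alteration. We follow the outline of the topological proof of Kawamata--Viehweg vanishing (see \cite{EV92}). A tame cover reduces the problem to the ideal sheaf of an ample divisor $H$. Scholze's primitive comparison theorem then turns a coherent class into a compactly supported \'etale class on the generic fiber of $X\setminus H$, and by Artin vanishing no alteration can kill such a class. The idea of studying finite covers through perverse sheaves on the generic fiber comes from \cite{Bha20} and \cite{BMP24}.

The passage from coherent to \'etale cohomology loses some $p$-power torsion. Estimates for this loss go back to Faltings \cite{Fal88}. Using the results of Bhatt, Morrow and Scholze \cite{BMS18} and the splitting argument of Deligne and Illusie \cite{DI87}, we bound it by $p^{n/(p-1)}$, up to an arbitrarily small power of $p$. Since the class is defined over $W$, a loss smaller than $p$ is no loss at all. The bound depends only on $n$, so it is unaffected by the tame cover. This is why our results are uniform in the coefficients of $\Delta$ and in the exponent $t$.

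\section{Preliminaries}

Throughout, $k$ is a perfect field of characteristic $p>0$ and $W=W(k)$. A \emph{$W$-variety} is a normal integral scheme that is flat and quasi-projective over $W$. Its relative dimension is denoted by $n$ and is assumed to be positive. An \emph{alteration} is a projective, surjective, generically finite morphism of $W$-varieties. A reduced divisor $\sum D_i$ on a smooth $W$-variety has \emph{simple normal crossings (SNC) over $W$} if every nonempty intersection of $s$ of the $D_i$ is smooth over $W$ of codimension $s$.

\subsection{Traces and $+$-regularity}
Let $Y$ be a projective $W$-variety with canonical sheaf $\omega_Y=\cO_Y(K_Y)$, and let $\cG$ be a coherent sheaf on $Y$. Coherent cohomology on $Y$ vanishes above degree $n$. This fact and Grothendieck duality give
\begin{equation}\label{eqn:duality}
H^n(Y,\cG/p^m)=H^n(Y,\cG)/p^m,\qquad \Hom_Y(\cG,\omega_Y)=\Hom_W(H^n(Y,\cG),W).
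\end{equation}
An alteration $f:Y\to Z$ has a trace map $\Tr:f_*\omega_Y\to\omega_Z$. It is compatible with composition, and we extend it to rational sections. For a $\Q$-Cartier $\Q$-divisor $\Gamma$ on $Z$, it sends $f_*\cO_Y(K_Y-\lfloor f^*\Gamma\rfloor)$ into $\cO_Z(K_Z-\lfloor\Gamma\rfloor)$. When $Z$ is projective, the map on global sections is dual under \eqref{eqn:duality} to the pull-back $H^n(Z,\cO_Z(\lfloor\Gamma\rfloor))\to H^n(Y,\cO_Y(\lfloor f^*\Gamma\rfloor))$.

\begin{defi}[{\cite[Section 6]{BMP23}}]
Let $Z$ be a projective $W$-variety, or the spectrum of a local ring of a $W$-variety at a point of characteristic $p$. Let $\Delta\ge0$ be a $\Q$-divisor on $Z$. The pair $(Z,\Delta)$ is \emph{globally $+$-regular} if the map
\[
\cO_Z\to f_*\cO_Y(\lfloor f^*\Delta\rfloor)
\]
splits for every finite surjective $f:Y\to Z$ with $Y$ normal and integral. In the local case we simply say \emph{$+$-regular}.
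\end{defi}

For such a finite map $f$, duality gives an isomorphism
\begin{equation}\label{eqn:finiteduality}
f_*\cO_Y(K_Y-\lfloor f^*(K_Z+\Delta)\rfloor)\cong \mathcal{H}om_Z\big(f_*\cO_Y(\lfloor f^*\Delta\rfloor),\cO_Z\big),
\end{equation}
under which the trace is evaluation at $1$. So a splitting is the same as a section of the left side with trace $1$.

\subsection{Log resolutions and test ideals}
A \emph{triple} $(Z,\Delta,\fa)$ over $W$ consists of a $W$-variety $Z$, a $\Q$-divisor $\Delta$ with $K_Z+\Delta$ $\Q$-Cartier, and a nonzero ideal sheaf $\fa$. We do not require $\Delta$ to be effective. A \emph{pair} is a triple with $\Delta\ge0$ and $\fa=\cO_Z$.

\begin{defi}\label{def:logres}
A \emph{log resolution over $W$} of $(Z,\Delta,\fa)$ is a projective birational morphism $\pi:X\to Z$ from a smooth $W$-variety, together with a divisor $D\subset X$ that is SNC over $W$, such that:
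\begin{enumerate}
\item $\fa\cO_X=\cO_X(-F)$ for a divisor $F$ supported on $D$;
\item $K_X-\pi^*(K_Z+\Delta)$ is supported on $D$;
\item there is a divisor $E\ge0$ supported on $D$ such that $-E$ is $\pi$-ample.
\end{enumerate}
In this case, the \emph{multiplier ideal} is
\[
\cJ(Z,\Delta,\fa^t)=\pi_*\cO_X\big(K_X-\lfloor\pi^*(K_Z+\Delta)+tF\rfloor\big).
\]
\end{defi}

If $Z$ is smooth over $W$ and $\Delta$ has SNC support over $W$, then the identity is a log resolution of $(Z,\Delta)$ over $W$, with $E=0$.

\begin{defi}\label{def:testideal}
For a triple $(Z,\Delta,\fa)$ and a rational number $t\ge0$, we set
\[
\tau_+(Z,\Delta,\fa^t)=\bigcap_{f}\Tr\Big(f_*\cO_Y\big(K_Y-\lfloor f^*(K_Z+\Delta)+tF_Y\rfloor\big)\Big).
\]
Here $f:Y\to Z$ runs over the alterations for which $\fa\cO_Y=\cO_Y(-F_Y)$ is invertible.
\end{defi}

This is the description of the test ideal found in characteristic $p$ by Blickle, Schwede and Tucker \cite{BST15}. See \cite[Section 4]{BMP23} and \cite{BMP24} for its relation to the other mixed characteristic test ideals.

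\subsection{Results from $p$-adic Hodge theory}
Let $C$ be a completed algebraic closure of $W[1/p]$, with ring of integers $\cO_C$ and maximal ideal $\fm_C$. An element of an $\cO_C$-module is \emph{almost zero} if it is killed by $\fm_C$. Put $\rho=\zeta_p-1$, where $\zeta_p$ is a primitive $p$-th root of unity. Then $\rho^{p-1}\cO_C=p\cO_C$.

Fix $m\ge1$ and put $\Lambda=\Z/p^m$. For a reduced proper $C$-scheme $S$, let $S^{\ad}$ be the associated adic space, with its \'etale topology. For an open subset $j:U\to S$, put
\[
\cI_U=j^{\ad}_!\Lambda\otimes_\Lambda\cO^+/p^m .
\]
This is the subsheaf of $\cO^+/p^m$ consisting of the sections whose stalks vanish over $(S\setminus U)^{\ad}$.

\begin{thm}[{\cite[Theorem 3.13]{Sch13b}}]\label{thm:primitive}
The natural map
\[
H^i_c(U,\Lambda)\otimes_\Lambda\cO_C/p^m\longrightarrow H^i(S^{\ad},\cI_U)
\]
has almost zero kernel and cokernel for every $i$.
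\end{thm}

The cited theorem applies to any constructible $\F_p$-sheaf on $S$, which gives the case $m=1$. The general case follows by induction on $m$ and the five lemma.

Next let $\fX$ be a smooth $p$-adic formal scheme over $\cO_C$ of relative dimension $n$. Let $\nu$ be the projection from the pro-\'etale site of its generic fiber to the Zariski site of $\fX$. Following \cite[Section 8]{BMS18}, we consider
\[
\tO=L\eta_\rho\,R\nu_*\widehat{\cO}^+\qquad\text{and}\qquad \cK=\tau^{\le n}R\nu_*\widehat{\cO}^+ .
\]
The complex $\tO$ is a commutative algebra object of $D(\cO_\fX)$. We trivialize all Breuil--Kisin twists.

\begin{thm}\label{thm:BMS}
With this notation, the following hold.
\begin{enumerate}
\item We have $\nu_*\widehat{\cO}^+=\cO_\fX$, and $R^i\nu_*\widehat{\cO}^+$ is killed by $\fm_C$ for $i>n$.
\item We have $\cH^1(\tO)\cong\Omega^1_{\fX/\cO_C}$, and multiplication induces $\bigwedge^i\cH^1(\tO)\cong\cH^i(\tO)$ for all $i\ge 0$.
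\item We have $\tau^{\le1}\tO\cong\hL_{\fX/\Z_p}[-1]$, where $\hL$ is the $p$-completed cotangent complex.
\item There are maps $a:\tO\to\cK$ and $b:\cK\to\tO$ in $D(\cO_\fX)$ such that $a$ is the identity on $\cH^0$ and $b\circ a=\rho^n$.
\end{enumerate}
\end{thm}

Part (1) is the local computation by almost purity; see \cite[Section 5]{Sch13a} and \cite[Section 8]{BMS18}. Parts (2) and (3) are \cite[Theorem 8.3, Corollary 8.13 and Proposition 8.15]{BMS18}. Part (4) is \cite[Lemma 6.9]{BMS18}.

\section{Coherent classes on the generic fiber}

In this section we prove the key case of Theorem~\ref{thm:introtrace}, namely Proposition~\ref{prop:key}.

\subsection{Bounding the loss.}
For a projective $W$-variety $Y$, specialization gives a morphism of ringed sites
\[
\lambda:(Y_C^{\ad},\cO^+)\to(Y,\cO_Y),
\]
which is functorial in $Y$. The next proposition is the only place where we use the bound on $n$, or that $W$ is unramified.

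\begin{prop}\label{prop:loss}
Let $X$ be a smooth projective $W$-variety of relative dimension $n\le p-2$. If the image of a class $x\in H^i(X,\cO_X/p^m)$ in $H^i(X_C^{\ad},\cO^+/p^m)$ is almost zero, then $x=0$.
\end{prop}

\begin{proof}
Let $\fX$ be the $p$-adic completion of $X\otimes_W\cO_C$. Its generic fiber is $X_C^{\ad}$ because $X$ is proper.

We first show that the unit $e:\cO_\fX\to\tO$ has a retraction. Since $k$ is perfect, we have $\hL_{W/\Z_p}=0$. The K\"unneth formula for the flat product $X\otimes_W\cO_C$ then gives
\[
\hL_{\fX/\Z_p}\cong\hL_{\fX/W}\cong\Omega^1_{\fX/\cO_C}\oplus\big(\hL_{\cO_C/W}\otimes_{\cO_C}\cO_\fX\big)\cong\Omega^1_{\fX/\cO_C}\oplus\cO_\fX[1].
\]
By Theorem~\ref{thm:BMS}(3), there is a map $s:\Omega^1_{\fX/\cO_C}[-1]\to\tO$ that is an isomorphism on $\cH^1$. We now argue as in \cite{DI87}. For $1\le i\le n$ the integer $i!$ is invertible, so antisymmetrization is a section of $(\Omega^1)^{\otimes i}\to\Omega^i$. By Theorem~\ref{thm:BMS}(2), the composite
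\[
\Omega^i_{\fX/\cO_C}[-i]\longrightarrow\big(\Omega^1_{\fX/\cO_C}[-1]\big)^{\otimes i}\xrightarrow{\ s^{\otimes i}\ }\tO^{\otimes i}\longrightarrow\tO
\]
is an isomorphism on $\cH^i$. Together with $e$, these maps give an isomorphism $\bigoplus_{i=0}^n\Omega^i_{\fX/\cO_C}[-i]\cong\tO$. Projection to the first summand is a retraction $r$ of $e$.

By Theorem~\ref{thm:BMS}(4), the natural map $\cO_\fX\to\cK$ equals $a\circ e$, and
\begin{equation}\label{eqn:retraction}
(r\circ b)\circ(a\circ e)=\rho^n .
\end{equation}
By Theorem~\ref{thm:BMS}(1) and the equality $\fm_C^2=\fm_C$, the map
\[
H^i(\fX,\cK\otimes^L\Z/p^m)\longrightarrow H^i(\fX,R\nu_*\widehat{\cO}^+\otimes^L\Z/p^m)=H^i(X_C^{\ad},\cO^+/p^m)
\]
has almost zero kernel. Hence the image of $x$ in the group on the left is almost zero. Applying \eqref{eqn:retraction}, we see that $\rho^n\fm_C$ kills the element
\[
x\otimes1\in H^i(X,\cO_X/p^m)\otimes_W\cO_C=H^i(\fX,\cO_\fX/p^m).
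\]
Suppose that $x\ne0$. Then its annihilator in $W$ is contained in $pW$. Since $\cO_C$ is flat over $W$, the annihilator of $x\otimes1$ is contained in $p\cO_C$. But $\rho^n\fm_C\not\subset p\cO_C$, because $n<p-1$. This is a contradiction.
\end{proof}

\subsection{Classes with compact support.}
Finite covers can kill \'etale cohomology with coefficients in $\Lambda=\Z/p^m$. They cannot kill compactly supported classes of middle degree on a smooth affine variety.

\begin{lem}\label{lem:Artin}
Let $U$ be a smooth affine $C$-scheme of pure dimension $n$. Let $f:V\to U$ be a proper surjective morphism that is finite \'etale over a dense open subset of $U$. Then
\[
f^*:H^n_c(U,\Lambda)\to H^n_c(V,\Lambda)
\]
is injective.
\end{lem}

\begin{proof}
Choose a dense affine open subset $j:U^\circ\to U$ over which $f$ is finite \'etale. Let $\cL$ be the local system $(f_*\Lambda)|_{U^\circ}$, which contains the constant sheaf $\Lambda$. Since $j$ is an affine open immersion, $P=Rj_*\cL[n]$ is perverse \cite[Corollaire 4.1.3]{BBD82}. Consider the composite of adjunction maps
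\[
\iota:\Lambda[n]\longrightarrow Rf_*\Lambda[n]\longrightarrow P.
\]
As $U$ is smooth, $\Lambda[n]$ is perverse, and each of its simple constituents is $\F_p[n]$ on a connected component of $U$. The perverse kernel of $\iota$ is supported on $U\setminus U^\circ$, so it is zero. Thus the cone $Q$ of $\iota$ is perverse.

Since $U$ is affine, Artin vanishing gives $H^{-1}_c(U,Q)=0$ \cite[Corollaire 4.1.2]{BBD82}. Hence $H^n_c(U,\Lambda)\to H^0_c(U,P)$ is injective. This map factors through $H^n_c(U,Rf_*\Lambda)=H^n_c(V,\Lambda)$, which proves the lemma.
\end{proof}

\begin{prop}\label{prop:key}
Let $X$ be a smooth projective $W$-variety of relative dimension $n\le p-2$. Let $H$ be an ample effective divisor on $X$, and let $f:Y\to X$ be an alteration. Suppose that $\eta\in H^n(X,\cO_X(-H)/p^m)$ satisfies
\[
f^*\eta=0\quad\text{in }H^n(Y,\cO_Y(-f^*H)/p^m).
\]
Then $\eta$ maps to zero in $H^n(X,\cO_X/p^m)$.
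\end{prop}

\begin{proof}
Put $U=(X\setminus H)_C$ and $V=f_C^{-1}(U)$. A local section $u$ of $\cO_X(-H)$ defines a section of $\cO^+$ that vanishes on $H_C^{\ad}$. The locus $\{|u|\le|p^m|\}$ is open and contains every point of $H_C^{\ad}$ at which $u$ is defined. On this locus $u$ lies in $p^m\cO^+$. So the class of $u$ in $\cO^+/p^m$ belongs to $\cI_U$, and we obtain a map $\cO_X(-H)/p^m\to\lambda_*\cI_U$. The same construction applies on $Y$. This gives a commutative diagram
\[
\begin{tikzcd}
H^n(Y,\cO_Y(-f^*H)/p^m)\arrow[d] & H^n(X,\cO_X(-H)/p^m)\arrow[l,"f^*"']\arrow[r]\arrow[d] & H^n(X,\cO_X/p^m)\arrow[d]\\
H^n(Y_C^{\ad},\cI_V) & H^n(X_C^{\ad},\cI_U)\arrow[l,"\varphi"']\arrow[r] & H^n(X_C^{\ad},\cO^+/p^m).
\end{tikzcd}
\]
The scheme $U$ is smooth and affine, and $V\to U$ is generically \'etale because $C$ has characteristic zero. By Lemma~\ref{lem:Artin}, the map $H^n_c(U,\Lambda)\to H^n_c(V,\Lambda)$ is injective. It stays injective after the flat base change $\Lambda\to\cO_C/p^m$. By Theorem~\ref{thm:primitive} for $X_C$ and $Y_C$, the kernel of $\varphi$ is therefore almost zero.

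It follows that the image of $\eta$ is almost zero in $H^n(X_C^{\ad},\cI_U)$, and hence in $H^n(X_C^{\ad},\cO^+/p^m)$. We conclude by Proposition~\ref{prop:loss}.
\end{proof}

\section{Surjectivity of the trace}

In this section we prove the following more precise form of Theorem~\ref{thm:introtrace}.

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective $W$-variety of relative dimension $n\le p-2$. Let $A$ be an ample $\Q$-divisor whose fractional part has SNC support over $W$. Then for every alteration $f:Y\to X$:
\begin{enumerate}
\item the map $H^n(X,\cO_X(-\lceil A\rceil))\to H^n(Y,\cO_Y(-\lceil f^*A\rceil))$ is a split injection of $W$-modules;
\item the map $\Tr:H^0(Y,K_Y+\lceil f^*A\rceil)\to H^0(X,K_X+\lceil A\rceil)$ is surjective.
\end{enumerate}
\end{thm}

\noindent\emph{Idea of the proof:} Proposition~\ref{prop:key} only detects classes that remain nonzero in the cohomology of the structure sheaf. So we construct a cover $X_2\to X$, still smooth over $W$, such that $\cO_X(-\lceil A\rceil)$ is a direct summand of the push-forward of $\cO_{X_2}$. The functions in this summand vanish along an ample divisor, which is what Proposition~\ref{prop:key} requires.

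\begin{proof}[Proof of Theorem~\ref{thm:main}]
The proof has four steps.

\medskip
\noindent\textbf{Step 1: Reductions.}
Part (2) follows from part (1) by \eqref{eqn:duality}. A map of finite $W$-modules that is injective modulo $p^m$ for every $m$ is a pure injection, and hence splits. By \eqref{eqn:duality} again, it suffices to fix $m\ge1$ and show that
\begin{equation}\label{eqn:goal}
f^*:H^n(X,\cO_X(-\lceil A\rceil)/p^m)\longrightarrow H^n(Y,\cO_Y(-\lceil f^*A\rceil)/p^m)
\end{equation}
is injective.

The map $W\to W(\overline k)$ is faithfully flat with geometrically regular fibers. So base change along it preserves normality and commutes with rounding. Treating each connected component separately, we may assume that $k$ is algebraically closed.

Write $A=\lfloor A\rfloor+\sum_ia_iD_i$ with $0<a_i<1$. By decreasing the $a_i$ slightly, we find an ample $\Q$-divisor $A'\le A$ with $\lceil A'\rceil=\lceil A\rceil$ whose denominators are prime to $p$. The map \eqref{eqn:goal} for $A'$ factors through the one for $A$. We may therefore assume that $NA$ is integral for some positive integer $N$ prime to $p$.

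\medskip
\noindent\textbf{Step 2: A Kawamata cover over $W$.}
The usual construction \cite[Theorem 1-1-1]{KMM87} works over $W$, as we now check. Choose a divisor $M$ such that each $NM-D_i$ is very ample and has vanishing $H^1$. Apply Bertini's theorem on $X_k$ and lift the resulting sections to $X$. This gives divisors $B_{ij}\in|NM-D_i|$, for $1\le j\le n$, such that $\sum_i D_i+\sum_{i,j}B_{ij}$ restricts to an SNC divisor on $X_k$. Since $X$ is proper, this divisor is SNC over $W$.

Choose rational functions $u_{ij}$ with $\divi(u_{ij})=D_i+B_{ij}-NM$. Let $g:X_1\to X$ be the normalization of $X$ in the field obtained by adjoining all the $u_{ij}^{1/N}$. This is a Galois cover whose group $G$ has order prime to $p$.

Let $x\in X$ be a closed point. If $x\in D_i$, then some $B_{ij}$ misses $x$, because $\dim X_k=n$. Hence, \'etale locally at $x$, each component of $X_1$ is obtained by extracting $N$-th roots of the local equations of those $D_i$ and $B_{ij}$ that contain $x$. These equations are part of a system of \'etale coordinates over $W$. Thus $X_1$ is smooth over $W$ and $g^*A$ is integral.

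Put $L=\cO_{X_1}(g^*A)$, an ample line bundle. Then $\cO_X(-\lceil A\rceil)=(g_*L^{-1})^G$, so the inclusion
\begin{equation}\label{eqn:split1}
\cO_X(-\lceil A\rceil)\longrightarrow g_*L^{-1}
\end{equation}
is split by averaging over $G$.

\medskip
\noindent\textbf{Step 3: A cyclic cover.}
Choose $N'\ge2$ prime to $p$ such that $L^{N'}$ is very ample and has vanishing $H^1$. As in Step 2, there is a section of $L^{N'}$ whose zero divisor is smooth over $W$. Let $h:X_2\to X_1$ be the associated cyclic cover. Then $X_2$ is a smooth projective $W$-variety of relative dimension $n$, and
\[
h_*\cO_{X_2}=\bigoplus_{i=0}^{N'-1}L^{-i}.
\]
The tautological section of $h^*L$ defines an ample effective divisor $H\subset X_2$, and identifies $h^*L^{-1}$ with $\cO_{X_2}(-H)$. The composite
\begin{equation}\label{eqn:split2}
L^{-1}\longrightarrow h_*\cO_{X_2}(-H)\longrightarrow h_*\cO_{X_2}
\end{equation}
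is the inclusion of the summand with $i=1$.

\medskip
\noindent\textbf{Step 4: Completion of the proof.}
Let $\eta$ be in the kernel of \eqref{eqn:goal}, and let $\eta_2\in H^n(X_2,\cO_{X_2}(-H)/p^m)$ be its pull-back. Let $Y_2$ be the normalization of a component of $Y\times_XX_2$ that dominates $X$. Then $f_2:Y_2\to X_2$ is an alteration.

The pull-back of $A$ to $Y_2$ is integral, so local sections of $\cO_Y(-\lceil f^*A\rceil)$ pull back to sections of $f_2^*h^*L^{-1}$. Hence $f_2^*\eta_2$ is the image of $f^*\eta$, and is zero. By Proposition~\ref{prop:key}, the class $\eta_2$ maps to zero in $H^n(X_2,\cO_{X_2}/p^m)$. On the other hand, \eqref{eqn:split1} and \eqref{eqn:split2} are split, so the composite
\[
H^n(X,\cO_X(-\lceil A\rceil)/p^m)\to H^n(X_2,\cO_{X_2}(-H)/p^m)\to H^n(X_2,\cO_{X_2}/p^m)
\]
is injective. Therefore $\eta=0$.
\end{proof}

\section{Log Fano pairs and test ideals}

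\subsection{Global $+$-regularity.}
We first deduce Theorem~\ref{thm:introFano}.

\begin{thm}\label{thm:logFano}
Let $(Z,\Delta)$ be a projective KLT pair over $W$ of relative dimension $n\le p-2$, with $-(K_Z+\Delta)$ ample. If $(Z,\Delta)$ has a log resolution over $W$, then it is globally $+$-regular.
\end{thm}

\begin{proof}
Let $\pi:X\to Z$, $D$ and $E$ be as in Definition~\ref{def:logres}. For a small rational $\varepsilon>0$, the $\Q$-divisor $A=-\pi^*(K_Z+\Delta)-\varepsilon E$ is ample, and its fractional part is supported on $D$. Moreover
\[
K_X+\lceil A\rceil=\lceil K_X-\pi^*(K_Z+\Delta)\rceil\ge0,
\]
because $(Z,\Delta)$ is KLT. Thus $1\in H^0(X,K_X+\lceil A\rceil)$.

Let $f:Y\to Z$ be finite and surjective with $Y$ normal and integral. Choose an alteration $f':Y'\to Z$ that factors through both $Y$ and $X$, and let $g:Y'\to X$ be the induced map. By Theorem~\ref{thm:main}, the section $1$ is the trace of an element of
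\[
H^0(Y',K_{Y'}+\lceil g^*A\rceil)\subset H^0(Y',K_{Y'}-\lfloor f'^*(K_Z+\Delta)\rfloor).
\]
Its trace to $Y$ is a global section of $\cO_Y(K_Y-\lfloor f^*(K_Z+\Delta)\rfloor)$ whose trace to $Z$ is $1$. By \eqref{eqn:finiteduality}, this is a splitting of $\cO_Z\to f_*\cO_Y(\lfloor f^*\Delta\rfloor)$.
\end{proof}

\subsection{Comparison with multiplier ideals.}
A twist by an ample divisor from $Z$ gives the local statement.

\begin{thm}\label{thm:testideal}
Let $(Z,\Delta,\fa)$ be a projective triple over $W$ of relative dimension $n\le p-2$ that has a log resolution over $W$. Then
\[
\tau_+(Z,\Delta,\fa^t)=\cJ(Z,\Delta,\fa^t)
\]
for every rational $t\ge0$. The same equality holds for the restriction of the triple to any nonempty open subset of $Z$.
\end{thm}

\begin{proof}
We use the notation of Definition~\ref{def:logres}. Put $\Gamma=\pi^*(K_Z+\Delta)+tF$ and $\cJ=\cJ(Z,\Delta,\fa^t)$. The resolution $\pi$ is one of the alterations in Definition~\ref{def:testideal}, so $\tau_+\subset\cJ$. Every alteration of $Z$, or of an open subset of $Z$, is dominated by the restriction of an alteration $g:Y\to X$. It therefore suffices to show that, for each such $g$, the map
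\begin{equation}\label{eqn:localtrace}
\Tr:\pi_*g_*\cO_Y(K_Y-\lfloor g^*\Gamma\rfloor)\longrightarrow\cJ
\end{equation}
is surjective.

Choose a rational $\varepsilon>0$ with $\lfloor\Gamma+\varepsilon E\rfloor=\lfloor\Gamma\rfloor$. Since $\cO_X(-F)$ is $\pi$-generated, the divisor $-\Gamma-\varepsilon E$ is $\pi$-ample. Choose a Cartier divisor $M$ on $Z$ so ample that $\cJ(M)$ is globally generated and $A=\pi^*M-\Gamma-\varepsilon E$ is ample. The fractional part of $A$ is supported on $D$, and we have
\[
H^0(X,K_X+\lceil A\rceil)=H^0(Z,\cJ(M)),\qquad \lceil g^*A\rceil\le g^*\pi^*M-\lfloor g^*\Gamma\rfloor .
\]
By Theorem~\ref{thm:main}, the twist of \eqref{eqn:localtrace} by $\cO_Z(M)$ is surjective on global sections. Since $\cJ(M)$ is globally generated, \eqref{eqn:localtrace} is surjective.
\end{proof}

\begin{cor}\label{cor:spread}
Let $Z$ be a normal complex quasi-projective variety, $\Delta$ a $\Q$-divisor with $K_Z+\Delta$ $\Q$-Cartier, and $\fa$ a nonzero ideal sheaf. Then these data have a model over a finitely generated subring $T\subset\C$ with the following property. For every perfect field $k$ of positive characteristic and every homomorphism $T\to W=W(k)$, we have
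\[
\tau_+(Z_W,\Delta_W,\fa_W^t)=\cJ(Z_W,\Delta_W,\fa_W^t)\quad\text{for all rational }t\ge0.
\]
\end{cor}

\begin{proof}
Choose a normal projective compactification of $Z$. After a normalized blow-up supported in the boundary, $K_Z+\Delta$ extends to a $\Q$-Cartier divisor on it. The ideal $\fa$ extends as well. Since $\Delta$ need not be effective, we obtain a projective triple over $\C$ that restricts to the given one.

By Hironaka's theorem, this triple has a log resolution that is a composite of blow-ups. Such a resolution carries a divisor $E$ as in Definition~\ref{def:logres}(3). Spread out all these data over $T$, and enlarge $T$ so that the fibers of the model are geometrically normal and geometrically integral, and so that the conditions of Definition~\ref{def:logres} hold over $T$ and after any base change $T\to W(k)$. Finally invert $(n+1)!$, where $n=\dim Z$. Now Theorem~\ref{thm:testideal} applies to every such base change.
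\end{proof}

\subsection{Plus-pure thresholds.}
Let $R_p$ be the localization of $\Z_p[x_1,\dots,x_n]$ at $\fm=(p,x_1,\dots,x_n)$. For a nonzero $h\in\fm R_p$, the \emph{plus-pure threshold} is
\[
\ppt_p(h)=\sup\{t\in\Q_{\ge0}\mid(\Spec R_p,\,t\divi(h))\text{ is $+$-regular}\}.
\]
It does not change upon completing $R_p$ \cite[Corollary 6.9]{BMP23}.

\begin{cor}\label{cor:ppt}
Let $h\in\Z[x_1,\dots,x_n]$ be nonzero with $h(0)=0$. Then $\ppt_p(h)=\lct_0(h)$ for all but finitely many primes $p$.
\end{cor}

\begin{proof}
A $+$-regular pair is KLT \cite[Section 6]{BMP23}. Localizing at the origin of the generic fiber gives $\ppt_p(h)\le\lct_0(h)$ for every $p$.

For the other inequality, carry out the proof of Corollary~\ref{cor:spread} for $(\A^n,0,(h))$, using a resolution defined over $\Q$. We may then take $T=\Z[1/N]$. After enlarging $N$, the image of each component of $D$ either contains the origin of $\A^n_\Q$ or is disjoint from the zero section of $\A^n_T$.

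Let $p\nmid N$ and $t<\lct_0(h)$. By the choice of $N$, the ideal $\cJ(\A^n_{\Z_p},h^t)$ is trivial at $\fm$. Hence so is $\tau_+(\A^n_{\Z_p},h^t)$. Every finite normal domain extension of $R_p$ is a localization of a finite cover of $\A^n_{\Z_p}$. By \eqref{eqn:finiteduality}, the pair $(\Spec R_p,t\divi(h))$ is therefore $+$-regular.
\end{proof}

\begin{rem}
The excluded primes can be read off from a resolution: they are the primes $p\le n+1$ and the primes of bad reduction. It does not matter whether $p$ divides the multiplicities of the exceptional divisors, since Step 1 of the proof of Theorem~\ref{thm:main} removes $p$ from all denominators.
\end{rem}

\section{Counterexamples in large dimension}\label{section:examples}

In this section we prove Theorem~\ref{thm:introexample}. On a Fermat hypersurface, the top cohomology class of the canonical bundle can become divisible by a fractional power of $p$ on a finite cover, and these exponents add up under products. Expansions of $p$-th roots like the one below are used in \cite{CPQ25} and \cite{BJP25} to bound plus-pure thresholds.

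Put $\varpi=p^{1/p}$. For an integer $d\ge3$ prime to $p$, let
\[
X_d=(x_0^d+\dots+x_d^d=0)\subset\PP^d_{\Z_p}.
\]
This is a smooth Fano scheme of relative dimension $d-1$, with $\omega_{X_d}\cong\cO(-1)$. The module $H^{d-1}(X_d,\omega_{X_d})\cong\Z_p$ is generated by the \v Cech class
\[
\eta_d=\left[\frac{x_0^{d-1}}{x_1\cdots x_d}\right]
\]
for the cover by the open sets $(x_i\ne0)$, $1\le i\le d$. Define
\[
c(d)=p-1-(d+1)\left\lfloor\frac{p-1}{d}\right\rfloor .
\]

\begin{lem}\label{lem:Fermat}
Suppose that $c(d)>0$. Then there is a normal integral $\Z_p[\varpi]$-scheme $Y_d$ and a finite surjective map $f:Y_d\to X_d$ such that $f^*\eta_d$ is divisible by $\varpi^{c(d)}$ in $H^{d-1}(Y_d,f^*\omega_{X_d})$.
\end{lem}

\begin{proof}
Consider the finite map $\PP^d_{\Z_p[\varpi]}\to\PP^d_{\Z_p}$ given by $x_i=y_i^p$. Let $Y_d$ be the normalization of a component of the preimage of $X_d$ that dominates $X_d$. On $Y_d$ we have
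\[
\Big(\sum_{i=0}^d y_i^d\Big)^p\equiv\sum_{i=0}^d x_i^d=0\pmod p.
\]
Since $Y_d$ is normal, it follows that $\sum_i y_i^d=\varpi u$ for a global section $u$ of the same line bundle.

Put $a=\lfloor(p-1)/d\rfloor$, so that $e=d(a+1)-p\ge0$. Then
\[
x_0^{d-1}=y_0^{e}\,(y_0^d)^{p-1-a}=y_0^{e}\,\big(\varpi u-y_1^d-\dots-y_d^d\big)^{p-1-a}.
\]
Each term in the expansion of the right side is an integer multiple of $y_0^e(\varpi u)^b\prod_{i\ge1}y_i^{dk_i}$, where $b+\sum_i k_i=p-1-a$. If some $k_i\ge a+1$, then the term is divisible by $y_i^p=x_i$, so it contributes a coboundary to $f^*\eta_d$. Otherwise $b\ge p-1-a-da=c(d)$. This proves the lemma.
\end{proof}

\begin{lem}\label{lem:smalld}
There is an integer $d\ge3$ prime to $p$ with $c(d)\ge1$ and $d-1\le3\sqrt p$.
\end{lem}

\begin{proof}
If $p\le7$, take $d=p+1$. Otherwise put $s=\lfloor\sqrt{(p-1)/2}\rfloor\ge2$ and $d=\lfloor(p-1)/s\rfloor+1$. Then $3\le d<p$ and $\lfloor(p-1)/d\rfloor\le s-1$. Hence
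\[
c(d)\ge p-1-\Big(\frac{p-1}{s}+2\Big)(s-1)=\frac{p-1}{s}-2(s-1)\ge2.
\]
Finally $s\ge\frac23\sqrt{(p-1)/2}$, so $d-1\le\frac32\sqrt{2(p-1)}<3\sqrt p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:introexample}]
Let $d$ be as in Lemma~\ref{lem:smalld}, and put $X=X_{p+1}\times_{\Z_p}X_d$. This is a smooth Fano scheme of relative dimension $n=p+d-1\le p+3\sqrt p$. By the K\"unneth formula, the external product $\eta$ of $\eta_{p+1}$ and $\eta_d$ generates $H^n(X,\omega_X)\cong\Z_p$.

Let $f:Y\to X$ be the normalization of a component of $Y_{p+1}\times_{\Z_p[\varpi]}Y_d$ that dominates $X$. We have $c(p+1)=p-1$ and $c(d)\ge1$. By Lemma~\ref{lem:Fermat}, the class $f^*\eta$ is divisible by $\varpi^p=p$. If $\cO_X\to f_*\cO_Y$ were split, then so would be $H^n(X,\omega_X)\to H^n(Y,f^*\omega_X)$, and $\eta$ would be divisible by $p$. Hence $X$ is not globally $+$-regular.
\end{proof}

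\begin{rem}
Take $p\ge13$ and $d$ as in Lemma~\ref{lem:smalld}. Then $d-1\le p-2$, so $X_d$ is globally $+$-regular by Theorem~\ref{thm:logFano}. The inequality $c(d)>0$ says that $(\sum_i x_i^d)^{p-1}\in(x_0^p,\dots,x_d^p)$, so the special fiber is not $F$-split by Fedder's criterion. Moreover, Lemma~\ref{lem:Fermat} shows that $X_d\otimes\Z_p[\varpi]$ is not globally $+$-regular. Thus Theorem~\ref{thm:introFano} cannot be obtained by lifting Frobenius splittings from the special fiber, and it fails over a ramified base.
\end{rem}

\end{document}
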